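# A (5/3 + ε)-approximation for Graph Balancing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Graph Balancing asks for an orientation of a weighted multigraph that minimizes the maximum weighted in-degree. The best known approximation ratio has been 1.75 since 2008. The best known bound on the integrality gap of the configuration LP is 1.749, and it does not come with a polynomial-time algorithm. We prove that the integrality gap is at most 5/3 and give a deterministic polynomial-time (5/3 + ε)-approximation. The algorithm applies an explicit function to the LP marginals and then performs Shmoys–Tardos rounding.

## 1. Introduction

Let $G=(V,E)$ be a multigraph, possibly with loops, with positive edge weights $w_e$. The *load* of a vertex in an orientation is the total weight of the edges oriented toward it. The *makespan* is the maximum load. For a function $f$ on edges we write $f(S)=\sum_{e\in S}f_e$, and we write $s^+=\max\{s,0\}$.

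The configuration LP with target $T$, denoted $\mathrm{CLP}(T)$, gives each vertex $v$ a probability distribution on the sets $C\subseteq\delta(v)$ with $w(C)\le T$. The *marginals* $x_{e,v}=\Pr_v[e\in C]$ must satisfy $\sum_{v\in e}x_{e,v}=1$ for every edge $e$. Since configurations are closed under taking subsets, this is equivalent to the usual formulation with inequalities [2, 6].

**Previous results.** Ebenlendr, Krčál and Sgall [3] gave a 1.75-approximation. Any ratio below 3/2 is NP-hard to achieve [1, 3], and the configuration LP has integrality gap at least 3/2 (see [5]). Jansen and Rohwedder [6] proved that the gap is at most 1.749, using a local search that is not known to run in polynomial time. Papers from 2026 still list 1.75 and 1.749 as the best known bounds [4, 8]. With orientation costs, Schwartz and Yeheskel [7] obtained trade-offs between cost and makespan, all with makespan factor at least 1.75.

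**New results.**

**Theorem 1.** *If $\mathrm{CLP}(T)$ is feasible, there is an orientation of makespan at most $5T/3$. It can be computed from the marginals in polynomial time. In particular, the integrality gap is at most $5/3$.*

**Theorem 2.** *Graph Balancing has a deterministic $(5/3+\varepsilon)$-approximation running in time polynomial in the input size and $1/\varepsilon$. Moreover, suppose we are given nonnegative orientation costs and a target $T$, and some orientation has makespan at most $T$ and cost $K$. Then we can find, in the same time, an orientation of makespan at most $(5/3+\varepsilon)T$ and cost at most $8K/5$.*

Wang and Sitters [10] and Schwartz and Yeheskel [7] orient the edges whose marginals exceed a threshold and then apply Shmoys–Tardos rounding [9]. We follow this outline, but we also change the marginals that remain fractional. As in [6], the configuration constraints on small edges are essential.

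We do not close the remaining interval between 3/2 and 5/3. Section 6 shows that no other transformation of the marginals of this kind improves our local bound.

## 2. The algorithm

Scale the weights so that $T=1$. Define
$$A(s)=\min\{|s|,\ 2(|s|-\tfrac1{18})^+\}.$$
This function is even, nondecreasing in $|s|$, and 2-Lipschitz. It vanishes for $|s|\le\frac1{18}$, equals $|s|$ for $|s|\ge\frac19$, and satisfies $|s|-\frac1{18}\le A(s)\le|s|$.

For $x\in[0,1]$ put $z=\frac43x-\frac16$ and $\zeta=z-\frac12$. Define
$$\varphi(w,x)=\begin{cases}0&\text{if } w>\frac12\text{ and }x<\frac38,\\[2pt] 1&\text{if } w>\frac12\text{ and }x>\frac58,\\[2pt] \operatorname{clip}\bigl(z+\operatorname{sgn}(\zeta)\min\{A(\zeta),(w-\frac13)^+\}\bigr)&\text{otherwise,}\end{cases}$$
where $\operatorname{clip}$ truncates to $[0,1]$. Replacing $x$ by $1-x$ negates $\zeta$, and in the last case the minimum is at most $\frac16$. Hence
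$$\varphi(w,x)+\varphi(w,1-x)=1,\qquad \varphi(w,1)=1,\qquad \varphi(w,x)\le\tfrac85x.\tag{1}$$

The analysis rests on a statement about a single vertex.

**Theorem 3 (local bound).** *Let $(x_e)$ be the marginals of a probability distribution on edge sets of weight at most $1$. Put $y_e=\varphi(w_e,x_e)$ and $Y(t)=\sum_{e:w_e>t}y_e$. Then*
$$L:=\int_0^\infty\lceil Y(t)\rceil\,dt\le\frac53.$$

**Proof of Theorem 1.** Set $y_{e,v}=\varphi(w_e,x_{e,v})$, and define $Y_v(t)$ at each vertex as above. By (1), $y$ satisfies the system
$$X\ge0,\qquad \sum_{v\in e}X_{e,v}=1\quad(e\in E),\qquad \sum_{e\in\delta(v):\,w_e>t}X_{e,v}\le\lceil Y_v(t)\rceil\quad(v\in V,\ t\ge0).$$
There are $O(|E|)$ distinct nontrivial constraints. Their supports form two laminar families, so the system is totally unimodular. We can therefore find an integral solution $X$ in polynomial time, of cost at most that of $y$. This step is essentially the rounding of [9]. By Theorem 3, the load of $v$ is
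$$\int_0^\infty\sum_{e\in\delta(v):\,w_e>t}X_{e,v}\,dt\le\int_0^\infty\lceil Y_v(t)\rceil\,dt\le\frac53.\qquad\square$$

**Proof of Theorem 2.** We use standard knapsack rounding. Given $T$, put $\hat w_e=\lfloor w_e|E|/(\varepsilon T)\rfloor$ and allow the sets $C$ with $\hat w(C)\le|E|/\varepsilon$. Every set of weight at most $T$ is allowed, and every allowed set has weight at most $(1+\varepsilon)T$.

The allowed sets at a vertex are the paths in the acyclic graph of the knapsack dynamic program. Representing distributions by unit flows gives an LP of polynomial size. If it is infeasible, the optimum exceeds $T$. Otherwise Theorem 1 gives makespan at most $\frac53(1+\varepsilon)T$. Scale the weights to integers, run binary search on $T$, and rescale $\varepsilon$.

With costs, minimize the cost of the marginals in this LP and use $y\le\frac85x$. $\square$

Sections 3–5 prove Theorem 3.

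## 3. Preliminaries for the local bound

Call an edge *heavy* if $w_e>\frac13$, *big* if $w_e>\frac12$, and *medium* if it is heavy but not big. Put $\eta_e=(w_e-\frac13)^+$. Two edges *conflict* if their weights sum to more than 1. A configuration contains at most two heavy edges.

Delete the edges with $y_e=0$. Let $J$ be the remaining set, which we may assume is nonempty. Multiply the distribution by $\frac43$ to obtain a measure $\mu$ of total mass $\frac43$ with
$$\mu(e\in C)=z_e+\tfrac16.$$

Call a big edge with $y_e=1$ *saturated*. For each edge with $y_e=1$, remove it from part of the configurations until $z_e=\frac23$ if it is big, and $z_e=1-\eta_e$ otherwise. Keep $y$ unchanged.

Write $\zeta_e=z_e-\frac12$ and $\xi_e=y_e-z_e$. Now $0<z_e\le1$ for all $e\in J$, and:

* a saturated edge has $z_e=\frac23$ and $\xi_e=\frac13$;
* every other edge has $\xi_e=\operatorname{sgn}(\zeta_e)\min\{A(\zeta_e),\eta_e\}$ and $|\xi_e|\le\frac16$;
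* every big edge has $\frac13\le z_e\le\frac23$.

An edge is *raised* if $\xi_e>0$. Such an edge is heavy and has $z_e>\frac12$. A heavy edge is *capped* if $\xi_e=-\eta_e$. Define
$$g_e=\eta_ez_e-\xi_e/3.$$
Every unsaturated edge has $g_e\ge0$.

Order $J$ by nonincreasing weight. The first edge is $e_0$, and the subscript 0 refers to it. An edge is a *leader* if the ceiling of the partial sum of $y$ increases at that edge. Exactly $\lceil Y(t)\rceil$ leaders have weight greater than $t$, so $L$ is the total weight of the leaders.

**Lemma 4.**

*(a) Conflicting edges $e,f$ satisfy $z_e+z_f\le1$. A set $S$ of heavy edges satisfies $z(S)\le\frac83-\frac{|S|}6$.*

*(b) A saturated edge is the only big edge. No leader other than $e_0$ is big.*

*(c) Let $e_0$ be big, and let $S\subseteq J\setminus\{e_0\}$ consist of heavy edges that conflict with $e_0$. Then $y_0+y(S)\le2$. If $z_0<\frac12$, then also $\xi_e\le z_0-y_0$ for all $e\in S$, and $y_0+\xi(S)\le\frac12$.*

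*Proof.* For (a), integrate $|C\cap\{e,f\}|\le1$ and $|C\cap S|\le2$.

For (b), the original marginals of the big edges in $J$ are at least $\frac38$ and sum to at most 1. So there are at most two big edges. If there are two, neither is saturated. Their $y$-values then sum to at most 1 by (1), because on big edges $\varphi$ is a nondecreasing function of $x$ alone.

For (c), put $d=1-z_0$. The configurations avoiding $e_0$ have mass $d+\frac16$. Hence $z_e\le d$ for $e\in S$, and $z(S)\le2d$. If $z_0\ge\frac12$, no edge of $S$ is raised, so $y_0+y(S)\le z_0+\frac13+2d<2$.

If $z_0<\frac12$, then $\xi_e\le A(\zeta_0)=z_0-y_0$ on $S$. At most two edges of $S$ are raised, since $z(S)\le\frac43$. Thus $y_0+\xi(S)\le z_0+A(\zeta_0)\le\frac12$, and again $y_0+y(S)<2$. $\square$

The offset $\frac16$ lets us discard configurations of total mass $\frac16$. Let
$$\Gamma=\max_\sigma\int w(J\setminus C)\,d\sigma,$$
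where $\sigma$ ranges over the measures $0\le\sigma\le\mu$ of mass $\frac16$. We have $(\mu-\sigma)(e\in C)=z_e+\sigma(e\notin C)$. Integrating $w(C)\le1$ against $\mu-\sigma$ gives
$$\sum_{e\in J}w_ez_e+\Gamma\le\frac76.\tag{2}$$

The next lemma limits what can follow a set of heavy edges.

**Lemma 5.** *Let $P$ be a set of at least two heavy edges whose two smallest weights are $a\le a'$, with $a\le\frac12$. Let $Q$ be a nonempty set of other edges, each of weight greater than $\max\{1-a-a',(1-a)/3\}$. Let $\Omega$ contain every configuration that meets $P\cup Q$, and put*
$$q=2\mu(\Omega)-z(P)-\frac{|P|+1}6.$$
*If $q\le\frac12$, then $y(Q)\le2q$.*

*Proof.* Put $j(C)=2-|C\cap P|$, so that $\int_\Omega j\,d\mu=q+\frac16$. For $j(C)=0,1,2$, the configuration $C$ contains at most $0,2,5$ edges of $Q$, respectively.

Hence $z_e\le q\le\frac12$ for $e\in Q$, so no edge of $Q$ is raised. It remains to show $z(Q)\le2q$. This is immediate if $|Q|\le2$. If $3\le|Q|\le4$, then $z(Q)\le2(q+\frac16)-\frac{|Q|}6\le2q$. If $|Q|\ge5$, then $z(Q)\le\frac52(q+\frac16)-\frac56\le2q$. $\square$

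## 4. When $e_0$ is big and conflicts with every other heavy edge

Put
$$u=z_0-\tfrac13,\qquad d=1-z_0,\qquad b=1-w_0,\qquad J'=J\setminus\{e_0\},\qquad J_t=\{e\in J':w_e>t\}.$$
Let $\Omega$ be the family of configurations avoiding $e_0$. It has mass $d+\frac16$. The edges of $J_b$, which include all heavy edges of $J'$, occur only in $\Omega$. Each $e\in J_b$ is missing from configurations of $\Omega$ of total mass $d-z_e\ge0$.

Let $k(t)=\lceil y_0+y(J_t)\rceil-1$ be the number of leaders in $J_t$. Define
$$M(t)=\sum_{e\in J_t\cap J_b}(d-z_e),\qquad H(t)=\min\{\tfrac16,M(t)\},\qquad D(t)=k(t)-z(J_t)-H(t).$$

Choose $\sigma$ greedily within $\Omega$ until it has mass $\frac16$. Take first the configurations missing the first edge of $J_b$, then those missing the second, and so on, and finally arbitrary ones.

For each prefix of $J_b$, either every chosen configuration misses an edge of the prefix, or all configurations of $\Omega$ that miss one are fully chosen. Hence $\int|J_t\setminus C|\,d\sigma\ge H(t)$, and $\Gamma\ge w_0/6+\int H$. Since $L=w_0+\int k$, inequality (2) gives
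$$L\le\tfrac76+w_0(\tfrac56-z_0)+\int D=\tfrac53-u-b(\tfrac12-u)+\int D.$$
It therefore suffices to prove
$$\int_0^\infty D(t)\,dt\le u+b(\tfrac12-u).\tag{3}$$

Directly from the definitions,
$$D(t)\le y_0+\xi(J_t)-H(t),\tag{4}$$
$$D(t)=k(t)-|J_t|\,d\qquad\text{if }J_t\subseteq J_b\text{ and }M(t)<\tfrac16.\tag{5}$$

### 4.1. The edge $e_0$ is saturated

Here $u=d=\frac13$. Every heavy edge of $J'$ is medium and has $z_e\le\frac13$, so it is capped. Let $a=\frac13+\eta\le\frac12$ be the maximum of $\frac13$ and the weights in $J'$.

For $t\ge a$ we have $D(t)=0$. For $t<a$ we have $\xi(J_t)\le-\eta$, and there are three possibilities:

* If $M(t)\ge\frac16$, then (4) gives $D(t)\le\frac56-\eta$.
* If $M(t)<\frac16$ and $t\ge b$, then (5) gives $D(t)\le\lceil|J_t|/3\rceil-|J_t|/3\le\frac23\le\frac56-\eta$.
* If $t<b$, then (4) gives $D(t)\le1-\eta$.

Thus $\int D\le a(\frac76-a)+\frac b6\le\frac13+\frac b6$, which is (3).

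### 4.2. Notation when $e_0$ is unsaturated

By Lemma 4(c), $J'$ contains at most one heavy leader. If there is one, let $a=\frac13+\eta\le\frac12$ be its weight. Let $P$ be the prefix of $J'$ ending with it, and put
$$h=y_0+y(P)-1\in(0,1],\qquad M_P=\sum_{e\in P}(d-z_e).$$
Also put $\tau=y_0-\frac16\ge0$.

If $M_P\ge\frac16$, then $H(t)=\frac16$ for $t<a$. Apply (4) below $\frac13$, use the definition of $D$ above $\frac13$, and use $g_e\ge0$ on $J'\setminus P$. This gives
$$\int D\le\frac\tau3+\frac{5\eta}6-g(P)\qquad\text{if }M_P\ge\tfrac16.\tag{6}$$

### 4.3. The edge $e_0$ is unsaturated and $z_0\ge\frac12$

No edge of $J'$ is raised. From $y_0\le\frac12+2\zeta_0$ we get $\tau\le2u$ and $y_0/3\le u-\zeta_0/3$.

If $J'$ has no heavy leader, then $D\le0$ above $\frac13$, so $\int D\le y_0/3\le u$.

If it has one and $M_P\ge\frac16$, then $g(P)\ge\eta\,y(P)\ge\eta(1-y_0)$. So (6) gives $\int D\le a\tau\le u$.

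If $M_P<\frac16$, then $D(t)\le1-|P|d$ for $\frac13\le t<a$. Consequently
$$\int D\le\frac{y_0}3+\Bigl[\eta(1-|P|d)+\frac{\xi(P)}3\Bigr].$$
We show that the bracket is at most $\zeta_0/3$. If $|P|\ge2$, it is at most $2\eta\zeta_0\le\zeta_0/3$.

Suppose $P=\{e\}$. The map $s\mapsto s+\operatorname{sgn}(s)A(s)$ is odd and increasing, and $\zeta_e\le-\zeta_0$. So $y_0+y_e>1$ forces $e$ to be capped, and then $\eta<\xi_0\le\zeta_0$. The bracket equals $\eta(z_0-\frac13)\le\zeta_0/3$.

### 4.4. The case $z_0<\frac12$

Now $0\le u<\frac16$. Put $A_0=A(\frac16-u)=z_0-y_0$. Since $A$ is 2-Lipschitz,
$$\tau=u+\tfrac16-A_0\le3u.$$
Lemma 4(c) gives $y_0+\xi(J_t)\le\frac12$, so $D(t)\le\frac12$ for all $t$ and $\xi(J')\le\frac13$. Every $e\in J_b$ has $y_e\le d+A_0=1-y_0$. Thus the first edge of $J_b$ is not a leader, and $|P|\ge2$ whenever $P$ is defined.

Let $R$ be the longest prefix of $J_b$ with $\sum_{e\in R}(d-z_e)<\frac16$. Some configuration of $\Omega$ contains all of $R$, so $w(R)\le1$. Define
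$$N(t)=\begin{cases}|J_t|&\text{if }J_t\subseteq R,\\3&\text{otherwise,}\end{cases}\qquad\qquad \rho=\begin{cases}\xi(J')^+&\text{if }\xi(J')\le\frac16,\\ \frac13&\text{otherwise.}\end{cases}$$
If $|R|\le2$, then $N(t)\le3$. If $|R|\ge3$, then $N(t)\le|R\cap J_t|$. Either way, $\int_0^{1/3}N\le1$.

We claim that
$$D(t)\le\rho+uN(t)+(\tfrac12-u)\mathbf 1[t<b]\qquad\text{for }t<\tfrac13.\tag{7}$$

Suppose first that $J_t\not\subseteq R$. If $t<b$, use $D(t)\le\frac12$. If $t\ge b$, then $M(t)\ge\frac16$, and (4) gives $D(t)\le\tau+\xi(J')\le3u+\rho$.

Now suppose $J_t\subseteq R$, and put $n=|J_t|$. By (5), $D(t)=k(t)-\frac{2n}3+nu$. Also
$$k(t)-\tfrac{2n}3<y_0+\xi(J')-nu\le\tfrac12.$$
The left side is a multiple of $\frac13$, so it is at most $\frac13$. If $\xi(J')\le\frac16$ and $n\ge3$, the middle expression is at most $\frac13$, so the left side is at most 0. The left side is also at most 0 when $n\le2$, since the first edge of $J_b$ is not a leader. This proves (7).

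**Case 1: $J'$ has no heavy leader.** The heavy edges of $J'$ have total $y$-value below 1, so at most one is raised. Hence $\xi(J')\le\frac16$ and $\rho/3\le\sum_{e\in J'}\eta_ez_e$. Since $\int_{1/3}^\infty D\le-\sum_{e\in J'}\eta_ez_e$, integrating (7) proves (3).

**Case 2: $M_P<\frac16$.** Then $P\subseteq R$, so $P$ consists of two edges, of weights $a\le a'=\frac13+\eta'$. Put $r=1-a-a'=\frac13-\eta-\eta'\ge0$.

The configurations of $\Omega$ that do not contain $P$ have mass below $\frac16$. So every other edge of $J_b$ occurs together with $P$ and has weight at most $r$. For $t\ge\max\{r,b\}$, equation (5) shows that $D(t)$ equals $2u-\frac13$ if $t<a$, equals $u-\frac23$ if $a\le t<a'$, and is 0 afterwards.

If $b>r$, this gives $\int D\le b/2$, which implies (3).

Suppose $b\le r$. We have
$$\int_0^rN+(a-r)+(a'-r)\le1,$$
by $N\le3$ if $R=P$, and by $w(R)\le1$ otherwise. Also $\frac13(a-r)+\frac23(a'-a)=\eta'$. So (7) gives
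$$\int D\le u+b(\tfrac12-u)+r\rho-\eta'.$$
Here $\xi(J')=\xi(P)\le\eta+\eta'$. Thus either $\rho\le\eta+\eta'$, or $\rho=\frac13$ and $r<\frac16<\eta+\eta'$. In both cases $r\rho\le(\eta+\eta')/3\le\eta'$, proving (3).

**Case 3: $M_P\ge\frac16$, and at most one edge of $P$ has $\xi_e>-\eta$.** For $e\in P$,
$$g_e=\eta y_e+(\eta_e-\eta)z_e-a\xi_e\ge\eta y_e-a\min\{\xi_e,\eta\}.$$
For $\xi_e>\eta$ this uses $\eta_e\ge\xi_e$ and $z_e>\frac12\ge a$. Since $|P|\ge2$, summing gives
$$g(P)\ge\eta(1-y_0)-a(\min\{A_0,\eta\}-\eta).$$
Put $m=\max\{A_0,\eta\}\le\frac16$. Then (6) gives $\int D\le a(u+\frac16-m)$, so it suffices to show $a(\frac16-m)\le(1-a)u$.

If $A_0=\frac16-u$, this follows from $a\le\frac12$. Otherwise $m\ge A_0\ge2(\frac19-u)$, so $u\ge\frac19-\frac m2$. Using $a\le\frac13+m$,
$$(1-a)u-a(\tfrac16-m)\ge(\tfrac23-m)(\tfrac19-\tfrac m2)-(\tfrac13+m)(\tfrac16-m)=\tfrac32m^2-\tfrac5{18}m+\tfrac1{54}.$$
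This quadratic has negative discriminant, so it is positive.

**Case 4: $M_P\ge\frac16$, and two edges $e,f\in P$ have $\xi_e,\xi_f>-\eta$.** These edges are not capped, and $z_e,z_f>\frac13$. Put $\lambda=\min\{2\eta,\frac19\}$. Let $Q$ consist of the edges of $J'\setminus P$ of weight greater than $\max\{b,\frac13-\lambda\}$.

We claim that $y_0+y(P\cup Q)\le2$. This is clear if $Q$ is empty. Otherwise Lemma 5 applies, with $q\le2d-z(P)-\frac16<\frac12$. Writing $\theta=y_0+\xi(P)$, it gives
$$y_0+y(P\cup Q)\le\theta+\tfrac73-4u-z(P).$$
If at most one edge of $P$ is raised, then $\theta\le\frac13+u$ and $z(P)>1-\theta$. Otherwise $\theta\le\frac12$ and $z(P)>1$. The claim follows in both cases.

Thus $k(t)=1$ for $\max\{b,\frac13-\lambda\}\le t<\frac13$. On this interval the bound (4) improves by at least $h$. The interval has length at least $\lambda-b/3$, because $\frac13-\lambda\ge\frac29$. So (6) improves to
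$$\int D\le u+\frac b3+\frac{5\eta}6-g(P)-\lambda h.$$
We have $\frac13<\frac12-u$ and $h\ge y_e+y_f-\frac56$. It therefore suffices to prove, for $e$ and likewise for $f$, that
$$g_e+\lambda y_e\ge\tfrac5{12}(\eta+\lambda).\tag{8}$$

Put $s=\min\{\xi_e,\eta\}$. As in Case 3,
$$g_e+\lambda y_e\ge(\eta+\lambda)z_e-(\tfrac13-\lambda)s.$$

* If $s\le0$, then $z_e\ge\frac5{12}+\frac s2$, because $A(\zeta)\ge2|\zeta|-\frac16$ for $|\zeta|\le\frac16$. Now (8) follows from $(\eta+\lambda)/2\le\frac13-\lambda$.
* If $s>0$ and $\lambda=2\eta$, then $z_e\ge\frac59$. So $(\eta+\lambda)(z_e-\frac5{12})\ge\frac5{12}\eta\ge\frac s3$.
* If $s>0$ and $\lambda=\frac19$, then $z_e\ge\frac12+s$. So $(\eta+\lambda)(z_e-\frac5{12})\ge(s+\frac19)(s+\frac1{12})\ge\frac29s$.

This proves (8), and completes the proof of (3).

## 5. The remaining case

Now either there is no big edge, or $e_0$ fits together with another heavy edge. In particular $\eta_e\le\frac13$ for every $e$. Suppose for contradiction that $L>\frac53$.

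Put $Z(t)=\sum_{e:w_e>t}z_e$ and
$$\Delta=L-\sum_ew_ez_e=\int_0^\infty\bigl(\lceil Y(t)\rceil-Z(t)\bigr)\,dt.$$
By (2), it suffices to show $\Delta\le\frac12+\Gamma$.

Let $W$ be the total weight of the non-leaders. Every configuration misses weight at least $L+W-1$, so
$$\Gamma\ge\tfrac19+\tfrac W6.\tag{9}$$
Put $\kappa_e=\eta_e-g_e$. For $t<\frac13$ we have $\lceil Y(t)\rceil-Z(t)\le1+\xi(J)$. Integrating exactly above $\frac13$ gives
$$\Delta\le\tfrac13+B,\qquad\text{where}\quad B=\sum_{\text{heavy leaders}}\kappa_e-\sum_{\text{heavy non-leaders}}g_e.\tag{10}$$
In particular, we are done whenever
$$B\le\tfrac5{18}+\tfrac W6.\tag{11}$$

**Lemma 6.** *Omitting the subscript $e$:*

*(a) A medium edge has $g\ge\frac\eta6+\eta^2$, and hence $\kappa\le\frac{5\eta}6-\eta^2\le\frac\eta3+\frac1{18}\le\frac19$. If also $z<\frac12$, then $g\ge\frac\eta3$ and $\kappa\le\frac5{54}$.*

*(b) An unsaturated heavy edge has $\kappa\le\max\{\frac\eta3+\frac1{18},\frac{5\eta}9\}\le\frac\eta3+\frac2{27}$.*

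*(c) A saturated edge has $\kappa=\frac\eta3+\frac19$.*

*Proof.* Part (c) is a substitution. For an unsaturated heavy edge there are three possibilities:

* If $z\ge\frac12$, then $z\ge\frac12+\xi$ and $0\le\xi\le\min\{\eta,\frac16\}$. So $g\ge\frac\eta2-\min\{\eta,\frac16\}(\frac13-\eta)$.
* If the edge is capped, it is medium, and $y>0$ gives $z>\eta$. So $g\ge\frac\eta3+\eta^2$.
* If $z<\frac12$ and the edge is not capped, then $z\ge\frac49+\xi$ and $\xi\le0$. So $g\ge\frac{4\eta}9$.

These bounds give (a) and (b). $\square$

There are at most three heavy leaders. Indeed, four or more heavy edges have total $z$-value at most 2. At most three of them are then raised, so their total $y$-value is at most $\frac83$.

From now on the subscripts $0,1,2$ refer to the heavy leaders $e_0,e_1,e_2$, in order, when they exist. The edges $e_1$ and $e_2$ are medium.

### 5.1. At most two heavy leaders

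With at most one heavy leader, $B\le\frac29$. With two that do not conflict, $B\le\frac13(\eta_0+\eta_1)+\frac16\le\frac5{18}$.

If the two conflict, then $e_0$ is big, and the heavy edge that fits with it is a non-leader. So $W>\frac13$, while $B\le\frac29+\frac19$. In each case (11) holds.

For the rest of the section there are three heavy leaders. By Lemma 4(c), $e_0$ and $e_2$ do not conflict, so
$$\eta_0+\eta_2\le\tfrac13.\tag{12}$$

### 5.2. A non-leader $f$ precedes $e_2$

Since $W\ge\frac13+\eta_2$, it suffices to show $B\le\frac13+\frac{\eta_2}6$.

If $e_0$ is unsaturated, Lemma 6 and (12) give
$$B\le\tfrac8{27}+\tfrac{\eta_2}2-\eta_2^2\le\tfrac8{27}+\tfrac1{36}+\tfrac{\eta_2}6<\tfrac13+\tfrac{\eta_2}6.$$

If $e_0$ is saturated, then $\kappa_0\le\frac29-\frac{\eta_2}3$. We need $\kappa_1+\kappa_2-g_f\le\frac19+\frac{\eta_2}2$. The medium edges $e_1,e_2,f$ have total $z$-value at most $\frac43$, so one of them has $z<\frac12$. Each possibility gives the required bound:

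* If it is $e_1$, then $\kappa_1\le\frac19-\frac1{54}$ and $\kappa_2-g_f\le\frac23\eta_2-2\eta_2^2\le\frac{\eta_2}2+\frac1{288}$.
* If it is $e_2$, then $\kappa_2\le\frac23\eta_2$ and $g_f\ge\frac16\eta_2$.
* If it is $f$, then $\kappa_2\le\frac56\eta_2$ and $g_f\ge\frac13\eta_2$.

We may now assume that $P=\{e_0,e_1,e_2\}$ consists of the first three edges. With $j(C)=2-|C\cap P|$, we have
$$\int j\,d\mu=\tfrac{13}6-z(P).\tag{13}$$

### 5.3. The case $z(P)>2$

By (13), the configurations with fewer than two edges of $P$ have mass below $\frac16$. So every other edge occurs with two edges of $P$, and has weight at most $r=\frac13-s$, where $s=\eta_1+\eta_2$. Using $\sum_{i}(1-z_i)<1$,
$$\Delta\le\sum_{i=0}^2(w_i-r)(1-z_i)+r(1+\xi(P))\le\bigl[(1-z_0)w_0+z_0w_1\bigr]+r\,\xi(P).$$
Also $z_0+z_1>1$, so $w_0+w_1\le1$.

If $w_0\le\frac12$ or $z_0\ge\frac12$, the bracket is at most $\frac12$, and $r\,\xi(P)\le(\frac13-s)(\frac13+s)\le\frac19$.

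Otherwise $\frac13\le z_0<\frac12$. The bracket is then at most $(2w_0+w_1)/3\le\frac59$, and $r\,\xi(P)\le(\frac13-s)s\le\frac1{36}$.

Either way, $\Delta\le\frac{11}{18}\le\frac12+\Gamma$ by (9).

### 5.4. The case $z(P)\le2$

Choose $\sigma$ by giving priority to configurations with $j(C)\ge1$. By (13), $\int j\,d\sigma\ge\frac16$. A configuration misses weight at least $w_2+j(C)w_1$. Therefore
$$\Gamma\ge\frac{w_1+w_2}6=\frac19+\frac{\eta_1+\eta_2}6.$$
For $i=1,2$ put $\kappa_i'=\kappa_i-\frac{\eta_i}6$, so that $\kappa_i'\le\frac23\eta_i-\eta_i^2\le\frac1{12}$. By (10), it suffices to show $\kappa_0+\kappa_1'+\kappa_2'\le\frac5{18}$.

If $e_0$ is unsaturated, Lemma 6(b) and (12) give
$$\kappa_0+\kappa_2'\le\max\{\tfrac16+\tfrac{\eta_2}3-\eta_2^2,\ \tfrac5{27}+\tfrac{\eta_2}9-\eta_2^2\}\le\tfrac7{36},$$
and we are done.

Let $e_0$ be saturated. We first sharpen (10). Put
$$\lambda=\tfrac12(\eta_1+\eta_2),\qquad h=y_1+y_2-1>0.$$
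Let $Q$ be the set of edges outside $P$ of weight greater than $\frac13-\lambda$. Since $\eta_1,\eta_2\le\frac16$, we have $\frac13-\lambda\ge\max\{1-w_1-w_2,(1-w_2)/3\}$.

In Lemma 5 take $\Omega$ to be all configurations, so that $q=2-z(P)$. If at most one of $e_1,e_2$ is raised, then $q<\xi(P)\le\frac12$. If both are raised, then $q<\frac13$ and $\xi(P)\le\frac23$. In both cases $q<\frac12$ and $q+\xi(P)\le1$. For nonempty $Q$ the lemma gives
$$y(P\cup Q)\le2+q+\xi(P)\le3.$$
The bound $y(P\cup Q)\le3$ is trivial if $Q$ is empty.

Hence $\lceil Y(t)\rceil=3\le Y(t)+1-h$ for $\frac13-\lambda\le t<\frac13$, and (10) improves by $\lambda h$. So it suffices to show $\kappa_0+\kappa_1'+\kappa_2'-\lambda h\le\frac5{18}$. This is equivalent to
$$F:=\frac{\eta_0+\eta_1+\eta_2}3-\frac19+\sum_{i=1}^2\Bigl(\frac{\xi_i}3-\eta_i\zeta_i\Bigr)-\lambda h\le\frac1{18}.$$

Write $\{e,f\}=\{e_1,e_2\}$ with $y_f\ge y_e$. Then $y_f>\frac12$, so $\zeta_f>0$. Lemma 4(a) gives $\eta_0+\eta_f\le\frac13$.

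**Case 1: $e$ is capped.** Put $v=y_f-\frac12$, so that $2\xi_f\le v\le\frac12$. From $h>0$ we get $-\zeta_e<v-\eta_e$. Thus
$$F\le(\eta_e-\eta_f)v-\eta_e^2+\xi_f(\tfrac13+\eta_f).$$
If $\eta_e\ge\eta_f$, this is at most $\eta_e(\frac12-\eta_e)\le\frac1{18}$. Otherwise it is at most
$$\xi_f(\tfrac13-\eta_f+2\eta_e)-\eta_e^2\le\tfrac{\eta_f}3-(\eta_f-\eta_e)^2\le\tfrac1{18}.$$

In the other two cases $e$ is not capped, so $z_e>\frac13$. Neither $e$ nor $f$ then conflicts with $e_0$, so $\eta_0+\eta_1\le\frac13$. Therefore
$$F\le\frac{\eta_2}3+\sum_{i=1}^2\Bigl(\frac{\xi_i}3-\eta_i\zeta_i\Bigr)-\lambda h,\qquad h=\sum_{i=1}^2(\zeta_i+\xi_i).\tag{14}$$

**Case 2: $\zeta_e\ge0$.** Then $\zeta_i\ge\xi_i\ge0$ for $i=1,2$, and (14) gives
$$F\le\tfrac{\eta_2}3+\xi_1(\tfrac13-2\eta_1-\eta_2)+\xi_2(\tfrac13-\eta_1-2\eta_2).$$
If $\eta_2\ge\frac19$, this is at most $\frac{\eta_2}3\le\frac1{18}$. Otherwise it is at most
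$$\eta_1(\tfrac13-2\eta_1)+\eta_2(\tfrac23-3\eta_2)\le\tfrac1{72}+\tfrac1{27}<\tfrac1{18}.$$

**Case 3: $\zeta_e<0$ and $e$ is not capped.** Then $\xi_e=-A(\zeta_e)$ and $|\zeta_e|<\frac16$. Put $\bar\xi=\xi_1+\xi_2$ and $\bar\zeta=\zeta_1+\zeta_2$. Rewrite (14) as
$$F\le\frac{\eta_2}3+\frac{\bar\xi}3-\eta_2(\bar\zeta+h)-(\eta_1-\eta_2)\Bigl(\zeta_1+\frac h2\Bigr).$$

If $\bar\xi\le0$, then $\bar\zeta=h-\bar\xi>0$. So $F\le\frac{\eta_2}3+\frac16(\frac16-\eta_2)\le\frac1{18}$.

If $\bar\xi>0$, then $A(\zeta_f)-A(\zeta_e)\ge\bar\xi$. The Lipschitz bound gives $\bar\zeta\ge\bar\xi/2$, and hence $h\ge3\bar\xi/2$. Also $-\zeta_1\le|\zeta_e|\le\frac1{18}+A(\zeta_e)\le\frac29-\bar\xi$. Since $\bar\xi\le\frac16$,
$$F\le\frac{\eta_2}3+\Bigl(\frac16-\eta_2\Bigr)\max\Bigl\{2\bar\xi,\ \frac29+\frac{\bar\xi}4\Bigr\}\le\frac1{18}.$$

This completes the proof of Theorem 3, and hence of Theorems 1 and 2. $\blacksquare$

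## 6. The local bound is optimal

**Proposition 7.** *Let $\psi(w,x)\in[0,1]$ satisfy $\psi(w,x)+\psi(w,1-x)\ge1$. If Theorem 3 holds with $\psi$ in place of $\varphi$ and $\alpha$ in place of $5/3$, then $\alpha\ge5/3$.*

*Proof.* Marginals can be lowered, and the ceiling function is left-continuous. So we may replace $\psi(w,x)$ by $\sup_{x'\le x}\psi(w,x')$ and assume that $\psi$ is nondecreasing in $x$. Put $\theta(w)=\inf\{x:\psi(w,x)>0\}\le\frac12$. Then $\psi(w,x)=1$ for $x>1-\theta(w)$.

Suppose $\alpha<\frac53$. Let $n$ be a large even integer, and put $b=1/n$, $\theta=\theta(1-b)$ and $\theta'=\theta(\frac12)$. Call edges of weight $b$ *grains*. Adding grains of total weight $s$, each with marginal $p$, increases $L$ by at least $s\,\psi(b,p)-b$.

With probability $x>\theta$, take an edge of weight $1-b$ and a uniformly random one of $n$ grains. Otherwise take all $n$ grains. Each grain has marginal $1-p$, where $p=(1-b)x$. Thus $\alpha\ge1-2b+\psi(b,1-p)$, and
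$$\psi(b,p)\ge2-\alpha-2b>0.\tag{15}$$
If $\theta=0$, this holds for arbitrarily small $p$. Then $\lfloor1/p\rfloor$ mutually exclusive grains make $L$ unbounded. So $\theta>0$, and we can fix $p<\theta$ satisfying (15).

Fix a set of $n/2$ grains and consider the following distributions.

* If $\theta'<\theta$, choose $x\in(\max\{\theta',p\},\theta)$. With probability $x$ take an edge of weight $\frac12$ and all the grains. Otherwise take an edge of weight $1-b$.
* If $\theta'>\theta$, do the same with $x\in(1-\theta',1-\theta)$.
* If $\theta'=\theta$, represent three edges of weight $\frac12$ by consecutive arcs on a circle of circumference 1. Give them lengths $1-\theta+\delta$, $1-\theta+\delta$ and $\theta+\delta$, where $3\delta=\theta-p$. Take the edges covering a uniformly random point. Add all the grains when only one edge is taken, which has probability $p$.

In each case the heavy edges alone give $L\ge\frac32-b$, and every grain has marginal at least $p$. By (15), $\alpha\ge\frac32-2b+\frac12(2-\alpha-2b)$. So $\alpha\ge\frac53-2b$, a contradiction for large $n$. $\square$

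Proposition 7 concerns this rounding method only. It is not a lower bound on the integrality gap, which we now know lies in $[3/2,\,5/3]$.
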